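\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{co}[tm]{Corollary}
\theoremstyle{definition}
\newtheorem{re}[tm]{Remark}
\newtheorem{exm}[tm]{Example}
\numberwithin{equation}{section}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\w}{\mathbf w}
\newcommand{\W}{\mathbf W}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Short time two-sided estimate of hypoelliptic heat kernel under the general H\"ormander condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We estimate the heat kernel of $\frac12\sum V_i^2+V_0$ from above and below in short time, on a Euclidean space or a compact manifold. The two bounds agree up to a constant factor in the exponent. They hold at every pair of points under the general H\"ormander condition, in which the drift takes part in the brackets. The exponent is the least number of non-degenerate steps of the skeleton ODE leading from one point to the other. We also prove an upper bound with the sharp constant in terms of the minimal energy of regular controls. It yields Varadhan's formula for small noise at every pair of points, and a large deviation principle for the pinned diffusion. The proofs rest on cutting the Brownian rough path into non-degenerate pieces, whose number has an exponential tail.
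\end{abstract}

\section{Introduction}

By H\"ormander's theorem \cite{ho}, the operator $\frac12\sum_{i=1}^rV_i^2+V_0$ has a smooth heat kernel $p_t(x,y)$ as soon as $V_1,\dots,V_r$ and their iterated brackets with $V_0,\dots,V_r$ span the tangent space. We call this the general H\"ormander condition. This paper is about the size of $p_t(x,y)$ for small $t$ under that condition.

Much is known when the drift plays no role. For $V_0=0$, the works of Jerison and S\'anchez-Calle \cite{js} and Kusuoka and Stroock \cite{ks3} give
\begin{equation}\label{gauss}
\frac{c\,e^{-Cd(x,y)^2/t}}{\mathrm{vol}\,B(x,\sqrt t)}\le p_t(x,y)\le\frac{C\,e^{-cd(x,y)^2/t}}{\mathrm{vol}\,B(x,\sqrt t)},
\end{equation}
where the distance and the balls are sub-Riemannian. L\'eandre \cite{le} identified the limit of $t\log p_t$, and Ben Arous \cite{ba} obtained a full expansion outside the cut locus. Inahama and Taniguchi \cite{it} carried the expansion to the cut locus by combining Malliavin calculus with rough paths. See also \cite{bbn,ns}.

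The theorem of \cite{it} is stated under the general H\"ormander condition. However, it asks the minimizers to be regular for the skeleton ODE \emph{without drift}. Its authors observe that this may seldom hold once the drift is really needed, and leave the matter for further study (Remark 2.3, \cite{it}). For the heat kernel itself the assumption does fail whenever $V_1,\dots,V_r$ are tangent to a foliation of positive codimension, as in kinetic models.

In that situation even the order of $\log p_t(x,y)$ seems to be known only for special operators. Bounds like (\ref{gauss}), with a control cost in place of $d^2/t$, hold for Kolmogorov operators and chains of ODEs (Polidoro \cite{po}, Delarue and Menozzi \cite{dm}). Related bounds hold for the Geman--Yor process (Cibelli, Polidoro and Rossi \cite{cpr}). But the control cost cannot be the general answer. The kernel may vanish on an open set, and near that set it may be far smaller than the cost predicts, as in the examples of Cinti, Menozzi and Polidoro \cite{cmp}. Other non-Gaussian effects of the drift are studied in \cite{bl,fr,pe}.

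Our main result (Theorem \ref{tm1}) is the estimate
\begin{equation}\label{main}
\frac{e^{-CN_t(x,y)}}{\Lambda(x,\sqrt t)}\le p_t(x,y)\le\frac{C\,e^{-N_t(x,y)}}{\Lambda(x,\sqrt t)} .
\end{equation}
Here $\Lambda$ is an explicit determinant of brackets. The number $N_t(x,y)$ is the value of a deterministic control problem: one counts the steps needed to go from $x$ to $y$ in time $t$, each step being the Brownian rescaling of a control from a fixed set. Three points should be noted.
\begin{enumerate}
\item No structure is imposed on the drift, and the brackets need not have constant rank.
\item The points are arbitrary. They may lie in the cut locus, be joined by abnormal minimizers, or approach the boundary of the support as $t\searrow0$.
\item The same quantity appears in both bounds. For $V_0=0$ we recover (\ref{gauss}).
\end{enumerate}
We know of no earlier two-sided estimate for this class of operators.

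The second result (Theorem \ref{tm2}) is an upper bound with exponent $(1-\delta)E_t(x,y)$. Here $E_t$ is the infimum of the energy over \emph{regular} controls, a quantity that goes back to Bismut \cite{bi}. For the kernel $p^\ve$ with noise of size $\ve$, Ben Arous and L\'eandre \cite{bl} proved
\begin{equation}\label{gap}
-E_1(x,y)\le\liminf_{\ve\searrow0}\ve^2\log p_1^\ve(x,y)\le\limsup_{\ve\searrow0}\ve^2\log p_1^\ve(x,y)\le-E_1^0(x,y),
\end{equation}
where $E^0_1$ is the infimum over all controls. The two energies may differ. We close this gap: the limit always exists and equals $-E_1(x,y)$. We also obtain a large deviation principle for the pinned diffusion (Theorem \ref{tm3}). For bracket generating $V_1,\dots,V_r$, such a principle is due to Inahama \cite{in}.

Let us describe the method. The lower bound in (\ref{main}) follows the classical route of Harnack chains, as in \cite{po,cmp}. The new point is that such chains lose only a constant factor in the exponent. We bisect the time interval until the Brownian rough path is neither too large nor too degenerate on each piece. Degeneracy is measured by a Gram matrix of iterated integrals, an idea of Kusuoka and Stroock \cite{ks2}. The number of pieces turns out to have an exponential tail. (For a count of pieces based on size alone, see Cass, Litterer and Lyons \cite{cll}.) Each piece is then replaced by a control with exactly the same endpoint. Here we match iterated integrals, in the spirit of \cite{ks3}, and use the continuity of the Lyons--It\^o map, as in \cite{it}.

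Section 2 contains the statements and some examples. Section 3 collects known tools. The replacement by controls is carried out in Section 4, and the bisection in Section 5. Section 6 gives a Harnack inequality along one step. Theorem \ref{tm1} is proved in Section 7, and Theorems \ref{tm2} and \ref{tm3} in Section 8.

\section{Setting, assumptions and main results}

\subsection{Setting}

Let $M$ be either $\R^d$ or a compact Riemannian manifold of dimension $d$. Integrals and densities refer to the Riemannian volume. For vector fields $V_0,\dots,V_r$, an $r$-dimensional Brownian motion $w$ and $\ve\in(0,1]$, consider
\begin{equation}\label{sde}
dX^\ve_t=\ve\sum_{i=1}^rV_i(X^\ve_t)\circ dw^i_t+V_0(X^\ve_t)\,dt,\qquad X_0^\ve=x .
\end{equation}
Its transition density is $p^\ve_t(x,y)$. We drop the superscript when $\ve=1$.

Let $\HH_t$ be the Cameron--Martin space over $[0,t]$, with $\|h\|^2=\int_0^t|h'_s|^2ds$, and let $\HH=\HH_1$. Our skeleton ODE keeps the drift:
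\[
d\phi_s=\sum_{i=1}^rV_i(\phi_s)\,dh_s^i+V_0(\phi_s)\,ds,\qquad\phi_0=x .
\]
A control $h\in\HH_t$ is \emph{regular} if the derivative of $\phi_t(x,\cdot)$ at $h$ is surjective. With $\inf\emptyset=\infty$, set
\[
E_t(x,y)=\inf\{\|h\|^2/2\mid h\in\HH_t\text{ is regular and }\phi_t(x,h)=y\}.
\]

A word is a finite sequence $I=(i_1,\dots,i_m)$ in $\{0,\dots,r\}$, possibly empty. Its weight $|I|$ counts the letter $0$ twice and the other letters once. For $\beta=(I,i)$ with $1\le i\le r$, put
\[
V_\beta=[V_{i_1},[\cdots[V_{i_m},V_i]\cdots]],\qquad|\beta|=|I|+1 .
\]

\subsection{Assumptions}

We impose two conditions throughout.

\medskip\noindent
{\bf (A1)}: $V_0,\dots,V_r$ are smooth, and bounded together with all their derivatives.

\medskip\noindent
{\bf (A2)}: There are an integer $L\ge2$ and $\kappa\in(0,1]$ such that
\[
\sum_{|\beta|\le L}\la V_\beta(x),\xi\ra^2\ge\kappa|\xi|^2\qquad(x\in M,\ \xi\in T^*_xM).
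\]

For smooth vector fields on a compact manifold, this is just the general H\"ormander condition at every point. Define
\[
Q_{x,\rho}=\sum_{|\beta|\le L}\rho^{2|\beta|}V_\beta(x)\otimes V_\beta(x),\qquad\Lambda(x,\rho)=(\det Q_{x,\rho})^{1/2}.
\]
Clearly
\begin{equation}\label{doubling}
\Lambda(x,\rho)\le\Lambda(x,a\rho)\le a^{dL}\Lambda(x,\rho)\qquad(a\ge1).
\end{equation}

\subsection{Main results}

For $k\in\HH$ put $k^0_s=s$. Define iterated integrals by $k_s^\emptyset=1$ and $k_s^{(I,j)}=\int_0^sk^I_u\,dk^j_u$. Set
\[
\Gamma(k)=\det\Bigl(\int_0^1k^I_sk^{I'}_s\,ds\Bigr)_{|I|,|I'|<L},\qquad
\A_n=\{k\in\HH\mid\|k\|\le n,\ \Gamma(k)\ge1/n\}.
\]
The set $\A_n$ depends only on $n,r,L$. For $\tau>0$ write
\[
\Phi_\tau(x,k)=\phi_\tau\bigl(x,\sqrt\tau\,k_{\cdot/\tau}\bigr).
\]
A \emph{step of duration $\tau$} is a move from $x$ to $\Phi_\tau(x,k)$ with $k\in\A_n$. Let $N_t(x,y)\in\{1,2,\dots,\infty\}$ be the least number of consecutive steps, with durations adding up to $t$, that lead from $x$ to $y$. The durations are otherwise free.

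\begin{tm}\label{tm1}
Assume {\bf (A1)} and {\bf (A2)}. There is $n_0=n_0(r,L)$ with the following property. For every $n\ge n_0$ there are $t_0,C>0$ such that
\[
\frac{e^{-CN_t(x,y)}}{\Lambda(x,\sqrt t)}\le p_t(x,y)\le\frac{C\,e^{-N_t(x,y)}}{\Lambda(x,\sqrt t)}\qquad(0<t\le t_0,\ x,y\in M).
\]
\end{tm}

\begin{tm}\label{tm2}
Assume {\bf (A1)} and {\bf (A2)}. There is $\nu>0$, and for every $\delta\in(0,1)$ there is $C_\delta>0$, such that for all $t,\ve\in(0,1]$ and $x,y\in M$,
\begin{align}
p_t(x,y)&\le\frac{C_\delta}{\Lambda(x,\sqrt t)}\,e^{-(1-\delta)E_t(x,y)},\label{up1}\\
p^\ve_t(x,y)&\le C_\delta(\ve t)^{-\nu}e^{-(1-\delta)E_t(x,y)/\ve^2}.\label{up2}
\end{align}
\end{tm}

Let $\mathcal P$ be the space of continuous paths $[0,1]\to M$ from $x$ to $y$, with the uniform topology. For $\gamma\in\mathcal P$, let $\mathcal I(\gamma)$ be the infimum of $\liminf_j\|h_j\|^2/2$ over all sequences of regular $h_j\in\HH$ such that $\phi_\cdot(x,h_j)$ belongs to $\mathcal P$ and converges to $\gamma$.

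\begin{tm}\label{tm3}
Assume {\bf (A1)} and {\bf (A2)}. For all $x,y\in M$,
\[
\lim_{\ve\searrow0}\ve^2\log p_1^\ve(x,y)=-E_1(x,y).
\]
If $E_1(x,y)<\infty$, the laws of $X^\ve$ conditioned on $X_1^\ve=y$ satisfy a large deviation principle on $\mathcal P$ with speed $\ve^{-2}$ and good rate function $\mathcal I-E_1(x,y)$.
\end{tm}

\begin{re}
By Theorem \ref{tm1}, different choices of $n\ge n_0$ give comparable $N_t$ for small $t$. Like (\ref{gauss}), that theorem determines the exponent only up to a constant factor; we claim no asymptotic expansion. Note also that the drift in (\ref{sde}) is not multiplied by $\ve^2$, unlike in \cite{it}.
\end{re}

\subsection{Examples}

Here $n$ is large. We use two consequences of Lemma \ref{gamma} below. Some $k^*\in\HH$ has $\Gamma(k^*)>0$. Moreover, $\Gamma$ has a positive lower bound on the paths whose increments on a given subinterval are a rescaled copy of $k^*$.

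\begin{exm}
Let $V_0=0$. Then
\[
\frac{d(x,y)^2}{n^2t}\le N_t(x,y)\le1+\frac{d(x,y)^2}{t}.
\]
Indeed, a control made of $N$ steps has norm at most $n\sqrt N$, hence length at most $n\sqrt{Nt}$. Conversely, let $k$ run through a copy of $k^*$ on $[0,1/3]$, retrace it on $[1/3,2/3]$, and then follow any control of length at most $1$ at constant speed. Such a step of duration $\tau$ reaches any point at distance less than $\sqrt\tau$. So $N$ equal steps cover any distance less than $\sqrt{Nt}$. Since $\Lambda(x,\rho)\asymp\mathrm{vol}\,B(x,\rho)$ by \cite{nsw}, Theorem \ref{tm1} becomes (\ref{gauss}).
\end{exm}

\begin{exm}\label{ex2}
On $\R^2$ let $V_1=\partial_1$ and $V_0=\sin^2x_1\,\partial_2$. Take $x=0$ and $y=(0,z)$ with $0<z\le ct^2$, where $c$ and $t$ are small. A multiple of $\sin(\pi s/t)$ is a regular control showing that $E_t(x,y)\le Cz/t^2$. On the other hand,
\[
N_t(x,y)\asymp t^2/z .
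\]
To see this, note that $1$ and $k^1$ are uniformly linearly independent in $L^2[0,1]$ for $k\in\A_n$. So a step of duration $\tau$ raises $x_2$ by at least $c\tau^2$, and $z\ge ct^2/N$. Conversely, fix a loop $k\in\A_n$ and use it $N$ times with durations $\tau_j$. This raises $x_2$ by an amount comparable to $\sum\tau_j^2$. By continuity in the $\tau_j$, every $z\in[Ct^2/N,ct^2]$ is reached.

Thus $N_t$ accounts for the cost of confining the Brownian motion, which the energy ignores. The drift $x_1^2\partial_2$ is treated in \cite{cmp}.
\end{exm}

\begin{exm}
Add $V_2=\sin^3x_1\,\partial_2$ to Example \ref{ex2} and take $x=y=0$. This is a bounded version of an example in \cite{bl}. The zero control gives $E^0_1=0$. A control is regular exactly when $g=\sin h^1\not\equiv0$. If it also returns to $0$, then
\[
\|g\|_{L^2}^2=-\int_0^1g^3\,dh^2\le\|g\|_\infty^2\|g\|_{L^2}\|h^2\|\le\|g\|_{L^2}^2\|h^1\|\,\|h^2\|.
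\]
Hence $E_1\ge1$. Now let $h^1$ be the Brownian rescaling of a fixed loop to $[0,\tau]$, extended by zero, and let $(h^2)'=-g^3\int g^2/\int g^6$. These regular controls return to $0$ and have bounded energy. As $\tau\searrow0$ they tend to zero in the rough path topology. So the two sides of (\ref{gap}) differ, and no neighborhood of the zero control excludes the regular ones. The constant path has $1\le\mathcal I<\infty$.
\end{exm}

\section{Preliminaries}

The constants $c,C>0$ may change from line to line. They never depend on points of $M$, on times or on $\ve$.

\subsection{Preliminaries from rough path theory}\label{rp}

Fix $1/3<\alpha'<\alpha<1/2$. Let $G\Omega_\alpha$ be the space of geometric $\alpha$-H\"older rough paths over $\R^r$ on $[0,1]$. We write $\|\w\|_\alpha$ for the H\"older norm with respect to the Carnot--Carath\'eodory metric. For an interval $\Delta\subset[0,1]$, let $\w^\Delta$ be the increment of $\w$ on $\Delta$, brought to $[0,1]$ by Brownian scaling. If $\Delta$ is divided into intervals $Z$, the triangle inequality gives
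\begin{equation}\label{subadd}
\|\w^\Delta\|_\alpha\le\sum_Z(|Z|/|\Delta|)^{1/2-\alpha}\|\w^Z\|_\alpha .
\end{equation}
The following facts can be found in Chapters 8--10 and 13 of \cite{fv}.

\medskip\noindent
{\bf (a)} Bounded subsets of $G\Omega_\alpha$ are relatively compact in $G\Omega_{\alpha'}$. Bounded subsets of $\HH$ are relatively compact in $G\Omega_\alpha$.

\medskip\noindent
{\bf (b)} The iterated integrals $w^I$, the function $\Gamma$, the translation $(\w,h)\mapsto\w+h$ by $h\in\HH$ and the map $\Phi_\tau$ extend to rough paths, and are Lipschitz on bounded sets. Solutions are also locally Lipschitz in the initial point and in the $C_b^4$-coefficients.

\medskip\noindent
{\bf (c)} The Brownian rough path $\W$ has full support in $G\Omega_\alpha$, and $\EE[e^{\|\W\|_\alpha}]<\infty$. Almost surely the lift commutes with all translations by $\HH$. Equations driven by $\W$ give the solutions of Stratonovich SDEs.

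\medskip\noindent
{\bf (d)} (Euler estimate.) Suppose $\|\w\|_\alpha,\|\tilde\w\|_\alpha\le R$ and $w_1^I=\tilde w_1^I$ for all $|I|\le L$. Then, for $\tau\le1$, the Riemannian distance between $\Phi_\tau(x,\w)$ and $\Phi_\tau(x,\tilde\w)$ is at most $C_R\tau^{(L+1)/2}$. For compact $M$ one applies the estimate after an embedding in a Euclidean space.

\subsection{Preliminaries on the heat kernel}

By Kusuoka and Stroock \cite{ks2}, Sections 2 and 3, the kernel is smooth. On $\R^d$ it has Gaussian decay in $x-y$ together with its derivatives, locally uniformly in $t>0$. Their estimate of the Malliavin covariance is polynomial in $t$ and $\kappa$, and gives
\begin{equation}\label{ks}
p_t(x,y)\le C(\kappa t)^{-\nu_0}\qquad(0<t\le1).
\end{equation}
Here $C$ and $\nu_0$ depend only on $M,r,L$ and the bounds in {\bf (A1)}.

Put $a_j=\dv V_j$. The adjoint operator is $\frac12\sum(V_i+a_i)^2-(V_0+a_0)$. By the \emph{reversed system} we mean $(-V_0,V_1,\dots,V_r)$. It satisfies the same assumptions. Let $\hat X$ be its diffusion started at $y$. The Feynman--Kac formula gives
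\begin{equation}\label{dual}
\int f(z)p_t(z,y)\,dz=\EE[f(\hat X_t)D_t],
\end{equation}
where $D_t=\exp(\sum_i\int_0^ta_i(\hat X)\circ dw^i-\int_0^ta_0(\hat X)ds)$. We have $\EE[D_t^2]\le C$ for $t\le2$.

\subsection{Rescaled charts}

Every iterated bracket of $V_0,\dots,V_r$ of weight $m$, except $V_0$ itself, has the form
\begin{equation}\label{module}
\sum_{|\beta|\le m\wedge L}c_\beta V_\beta,\qquad c_\beta\in C_b^\infty(M).
\end{equation}
This follows from the Jacobi identity if $m\le L$, and from {\bf (A2)} otherwise.

\begin{lm}\label{vol}
If $s\le t\le1$ and $h\in\HH_s$, then
\[
|\log\Lambda(\phi_s(x,h),\sqrt t)-\log\Lambda(x,\sqrt t)|\le C(1+\|h\|).
\]
\end{lm}

\begin{proof}
Let $Q'$ be the Lie derivative of $Q=Q_{\cdot,\rho}$ along $V_j$, where $\rho=\sqrt t$. By (\ref{module}), $\pm Q'\le C\rho^{-1}Q$ for $j\ge1$ and $\pm Q'\le C\rho^{-2}Q$ for $j=0$. Since $V_j\log\Lambda=\frac12\mathrm{tr}(Q^{-1}Q')+a_j$, it remains to integrate along the trajectory and use $\int|h'|\le\sqrt t\|h\|$.
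\end{proof}

We use the scaling theorem of Nagel, Stein and Wainger \cite{nsw}, in the quantitative form of \cite{st,ss}. By (\ref{module}) it applies to the fields $V_\beta$, $|\beta|\le L$, with degrees $|\beta|$. Let $B$ be the unit ball of $\R^d$. The theorem provides $c_0>0$ and, for each $x\in M$ and $\rho\in(0,1]$, indices $\beta_1,\dots,\beta_d$ such that
\[
\Theta(\zeta)=\exp\Bigl(c_0\sum_j\zeta_j\rho^{|\beta_j|}V_{\beta_j}\Bigr)(x)
\]
embeds $B$ in $M$ with Jacobian comparable to $\Lambda(x,\rho)$. Moreover, the pullbacks of $\rho^{|\beta|}V_\beta$ are bounded in every $C^m$ and span $\R^d$ uniformly. The constants depend only on bounds for the fields and for the coefficients in (\ref{module}), so they are uniform in $x$ and $\rho$.

We let this chart move with the drift. For $|s|\le1$ set
\[
\Xi_s=e^{\rho^2sV_0}\circ\Theta,\qquad W_\beta(s,\cdot)=\Xi_s^*(\rho^{|\beta|}V_\beta).
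\]
We call $\Xi$ the chart at $(x,\rho)$. The Jacobian of $\Xi_s$ is again comparable to $\Lambda(x,\rho)$. We have $\partial_sW_\beta=\Xi_s^*(\rho^{|\beta|+2}[V_0,V_\beta])$. By (\ref{module}), this is a linear ODE for $(W_\beta)_{|\beta|\le L}$ whose coefficients are bounded in every $C^m$. Hence the $W_\beta$ are bounded in every $C^m((-1,1)\times B)$ and span $\R^d$ uniformly. They are iterated brackets of $\partial_s,W_1,\dots,W_r$.

By the box of radius $\delta$ about $(s_0,\zeta_0)$ we mean $\{|s-s_0|<\delta,\ |\zeta-\zeta_0|<\delta\}$.

\begin{lm}\label{mean}
Let $u(s,\zeta)$ be $p_{T-\rho^2s}(\Xi_s\zeta,y)$ or $p_{T+\rho^2s}(y,\Xi_s\zeta)$. Let $\mathcal Q\subset(-1,1)\times B$ be a box of radius $\delta$ about $(s_0,\zeta_0)$ on which the time index is positive. Then $u(s_0,\zeta_0)\le C_\delta\int_{\mathcal Q}u$. In particular,
\begin{equation}\label{diag}
p_t(x,y)\le\frac{C}{\Lambda(x,\sqrt t)\vee\Lambda(y,\sqrt t)}\qquad(0<t\le1,\ x,y\in M).
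\end{equation}
\end{lm}

\begin{proof}
We have $Pu=0$, where $P$ is one of
\[
\partial_s+\tfrac12\sum W_i^2,\qquad-\partial_s+\tfrac12\sum(W_i+\rho\,a_i\circ\Xi)^2-\rho^2a_0\circ\Xi .
\]
These operators have coefficients bounded in every $C^m$ and satisfy H\"ormander's condition uniformly. For such a family there is $\sigma>0$ with
\[
\|\chi u\|_{H^{m+\sigma}}\le C(\|\chi'Pu\|_{H^m}+\|\chi'u\|_{H^m})\qquad(m\in\R)
\]
for nested cutoffs $\chi,\chi'$, where $C$ is uniform in the family. (See \cite{ho,ko}, and Appendix B of \cite{cht} for the uniformity.) Iterating from $m=-d-1$ and using the Sobolev embedding gives the first claim.

For (\ref{diag}), use the charts at $(x,\sqrt t)$ and $(y,\sqrt t)$ with $T=t$ and $\delta=1/2$. By (\ref{dual}), the integral of $p_s$ in either variable is bounded for $s\le2$.
\end{proof}

\section{Some computations for non-degenerate paths}

The constants in this section and the next do not depend on $\kappa$.

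Let $\mathbb T$ be the free associative algebra on $e_0,\dots,e_r$ modulo the words of weight greater than $L$. Put $S_s(\w)=\sum_{|I|\le L}w^I_se_{i_1}\cdots e_{i_m}$.

\begin{lm}\label{gamma}
{\rm (i)} $\Gamma(\w)\ge|\Delta|^{q_0}\Gamma(\w^\Delta)$, where $q_0=\sum_{|I|<L}(|I|+1)$.

{\rm (ii)} If $\check k_s=k_{1-s}-k_1$, then $\Gamma(\check k)=\Gamma(k)$.

{\rm (iii)} $\Gamma(\W)>0$ almost surely.
\end{lm}

\begin{proof}
In (i) and (ii) we truncate at weight $L-1$. Left multiplication by any $S_a$ is then a unipotent linear map. For $\Delta=[a,b]$, Chen's identity says that $S_{a+|\Delta|u}(\w)$ is obtained from $S_u(\w^\Delta)$ by multiplying the $I$th component by $|\Delta|^{|I|/2}$, and then multiplying on the left by $S_a(\w)$. So the Gram matrix over $\Delta$ has determinant $|\Delta|^{q_0}\Gamma(\w^\Delta)$. It is dominated by the Gram matrix over $[0,1]$, which proves (i).

Next, $S_s(\check k)$ is the image of $S_1(k)^{-1}S_{1-s}(k)$ under the automorphism $e_0\mapsto-e_0$. This proves (ii).

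For (iii), choose partitions along which, almost surely, the discrete covariation of $w^{(I,j)}$ with $w^i$ converges uniformly to $\delta_{ij}\int_0^\cdot w^Ids$ for all $I,j$ and $i\ge1$. On this event we show, by induction on the maximal length of the words, that the functions $w^I$ are linearly independent. Let $\sum c_Iw^I\equiv0$. Setting $s=0$ gives $c_\emptyset=0$. The covariation with $w^i$ gives $\sum_Ic_{(I,i)}w^I\equiv0$, so $c_{(I,i)}=0$ for $i\ge1$. Differentiating what remains gives $c_{(I,0)}=0$.
\end{proof}

By (ii), a step of the reversed system from $y$ to $z$, run backwards, is a step of the original system from $z$ to $y$.

For $k\in\HH$, let $\psi_s$, $0\le s\le1$, solve $d\psi=\sqrt\tau\sum V_i(\psi)dk^i+\tau V_0(\psi)ds$ with $\psi_0=x$. Let $J_s$ be its Jacobian in $x$. Then $\psi_1=\Phi_\tau(x,k)$, and the derivative in $k$ is
\begin{equation}\label{deriv}
D\Phi_\tau=J_1\circ\mathcal R,\qquad\mathcal Rl=\sqrt\tau\sum_i\int_0^1J_s^{-1}V_i(\psi_s)\,dl^i_s .
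\end{equation}

\begin{lm}\label{gram}
For every $n$ there is $c>0$ such that $\mathcal R\mathcal R^*\ge cQ_{x,\sqrt\tau}$ for all $k\in\A_n$, $x\in M$ and $\tau\le c\kappa$. In particular, $D\Phi_\tau D\Phi_\tau^*\ge c\kappa\tau^L$, and the control of such a step is regular.
\end{lm}

\begin{proof}
The maps $J_s^{\pm1}$ are bounded in terms of $n$. For a vector field $U$,
\[
d(J_s^{-1}U(\psi_s))=\sqrt\tau\sum_iJ_s^{-1}[V_i,U](\psi_s)dk^i_s+\tau J_s^{-1}[V_0,U](\psi_s)ds .
\]
Iterating this identity gives
\[
\sqrt\tau J_s^{-1}V_i(\psi_s)=\sum_{|I|<L}\tau^{(|I|+1)/2}k^I_sV_{(I,i)}(x)+O(\tau^{(L+1)/2}).
\]
The Gram matrix of the $k^I$ has bounded entries and determinant at least $1/n$. So its least eigenvalue is bounded below, and
\[
\mathcal R\mathcal R^*\ge cQ_{x,\sqrt\tau}-C\tau^{L+1}.
\]
Since $Q_{x,\sqrt\tau}\ge\kappa\tau^L$, the last term is absorbed when $\tau/\kappa$ is small.
\end{proof}

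We say that $\w\in G\Omega_\alpha$ is \emph{$R$-good} if $\|\w\|_\alpha\le R$ and $\Gamma(\w)\ge1/R$. A good rough path acts on $M$ exactly as a step does.

\begin{lm}\label{replace}
For every $R$ there are $n=n(R,r,L)$ and $c>0$ with the following property. If $\w$ is $R$-good, $x\in M$ and $\tau\le c\kappa$, then $\Phi_\tau(x,\w)=\Phi_\tau(x,k)$ for some $k\in\A_n$.
\end{lm}

\begin{proof}
We first find $m=m(R,r,L)$ such that $S_1(\w)\in S_1(\A_m)$ for all $R$-good $\w$. Define $e_\beta\in\mathbb T$ by the same brackets as $V_\beta$. Their span $\mathfrak n$ is an ideal of the Lie algebra generated by $e_0,\dots,e_r$. Hence $S_1$ takes values in the closed submanifold $\Sigma=\exp(\mathfrak n)\exp(e_0)$. For $l\in\HH$,
\[
\frac{d}{da}\Big|_{a=0}S_1(\w+al)=\Bigl(\sum_{|I|<L}\sum_{i=1}^r\int_0^1w^I_s\,dl^i_s\;e_{(I,i)}\Bigr)S_1(\w).
\]
For smooth paths this is the variation of constants formula. It extends to rough paths by continuity, since $S_1(\w+al)$ is a polynomial in $a$ of bounded degree. If $\Gamma(\w)>0$, the derivative is onto the tangent space of $\Sigma$.

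Let $\mathcal G$ be the closure in $G\Omega_{\alpha'}$ of the $R$-good paths. It is compact, and $\Gamma\ge1/R$ on it. Fix $\w\in\mathcal G$. Choose a finite-dimensional subspace of $\HH$ on which the above derivative is bijective, a small closed ball $B_0$ about $0$ in it, and $k_j\in\HH$ converging to $\w$. On $B_0$, the maps $l\mapsto S_1(k_j+l)$ converge in $C^1$ to $l\mapsto S_1(\w+l)$. So for large $j$ the image contains a neighborhood of $S_1(\w)$ in $\Sigma$, and $\Gamma(k_j+l)\ge1/(2R)$ on $B_0$. This neighborhood lies in $S_1(\A_m)$ for some $m$. Finitely many such neighborhoods cover $S_1(\mathcal G)$, so one $m$ works for all $\w$.

Set $n=2m$. Since $\Gamma$ is Lipschitz on bounded subsets of $\HH$, there is $b>0$ such that the closed $b$-neighborhood of $\A_m$ in $\HH$ lies in $\A_n$. Given a good $\w$, take $k_0\in\A_m$ with $S_1(k_0)=S_1(\w)$. By {\bf (d)}, a geodesic of length at most $C\tau^{(L+1)/2}$ joins $\Phi_\tau(x,k_0)$ to $\Phi_\tau(x,\w)$. Lift it to $\HH$, starting at $k_0$, by means of the right inverse $D\Phi_\tau^*(D\Phi_\tau D\Phi_\tau^*)^{-1}$. By Lemma \ref{gram}, as long as the lift stays in $\A_n$ its length is at most $C\sqrt{\tau/\kappa}$. This is less than $b$ if $\tau\le c\kappa$. Hence the whole geodesic lifts, and the endpoint of the lift is the required $k$.
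\end{proof}

\section{Exponential estimate for the bisection}

Call a dyadic interval $\Delta\subset[0,1]$ \emph{bad} if $\W^\Delta$ is not $R$-good. The next lemma is the key to both upper bounds. The intervals in it may be nested.

\begin{lm}\label{key}
For every $\eta>0$ there is $R=R(\eta,r,L)$ such that, for every family $\mathcal T$ of $m$ distinct dyadic intervals,
\[
\PP(\text{all }\Delta\in\mathcal T\text{ are bad})\le\eta^m .
\]
\end{lm}

\begin{proof}
First we consider the event that $\|\W^\Delta\|_\alpha>R$ for all $\Delta\in\mathcal T$. Consecutive endpoints of members of $\mathcal T$ bound at most $2m$ intervals $Z$. The $\W^Z$ are independent copies of $\W$. Each $Z$ lies in at most one dyadic interval of each length. So (\ref{subadd}) gives
\[
\sum_{\Delta\in\mathcal T}\|\W^\Delta\|_\alpha\le c_\alpha\sum_Z\|\W^Z\|_\alpha,\qquad c_\alpha=(1-2^{\alpha-1/2})^{-1}.
\]
By Chebyshev's inequality, the event has probability at most
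\[
\bigl(e^{-R/c_\alpha}\,\EE[e^{\|\W\|_\alpha}]^2\bigr)^m .
\]

Next we consider the event that $\Gamma(\W^\Delta)<1/R$ for all $\Delta\in\mathcal T$. Inclusion makes $\mathcal T$ a forest. A finite forest has more leaves than vertices with two or more children. So at least $m/2$ members of $\mathcal T$ have at most one child. For each such $\Delta$, choose a half $\Delta'$ that contains no member of $\mathcal T$. These halves do not overlap: if $\Delta_1\subsetneq\Delta_2$, then $\Delta_1$ lies in the half of $\Delta_2$ other than $\Delta_2'$. Hence the $\W^{\Delta'}$ are independent. By Lemma \ref{gamma} (i), the event has probability at most
\[
\PP\bigl(\Gamma(\W)<2^{q_0}/R\bigr)^{m/2}.
\]

By Lemma \ref{gamma} (iii), both bounds are at most $\eta_R^m$, where $\eta_R\to0$ as $R\to\infty$. If all members of $\mathcal T$ are bad, one of the two events occurs for a subfamily with at least $m/2$ members. For large $R$ this has probability at most $2^{m+1}\eta_R^{m/2}\le\eta^m$.
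\end{proof}

\begin{co}\label{tail}
There are $n_0=n_0(r,L)$ and $c>0$ such that, for $n\ge n_0$, $t\le c\kappa$ and $m=0,1,\dots$,
\[
\PP(N_t(x,X_t)>m)\le e^{-8m},\qquad\PP(N_t(\hat X_t,y)>m)\le e^{-8m}.
\]
\end{co}

\begin{proof}
The sets $\{N_t\le m\}$ are $\sigma$-compact, so $N_t$ is Borel. Take $R$ from Lemma \ref{key} with $4\eta=e^{-8}$, and $n_0$ from Lemma \ref{replace}.Rescale the Brownian motion from $[0,t]$ to $[0,1]$. Starting with $[0,1]$, bisect every bad interval and keep every good one. If there are at least $m$ bisections, then some rooted subtree of the dyadic tree with $m$ vertices consists of bad intervals. There are at most $4^m$ such subtrees, so this has probability at most $e^{-8m}$.

Otherwise $[0,1]$ is cut into at most $m$ good intervals. By the flow property and Lemma \ref{replace}, the diffusion makes one step over each of them. The second bound follows in the same way from the reversed system.
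\end{proof}

\section{Harnack inequality along a step}

We begin with a quantitative form of the positivity argument of \cite{bi,bl,aks}. For orthonormal $l_1,\dots,l_d\in\HH$ and $a\in\R^d$, write $a\cdot l=\sum a_jl_j$. Let $B_b$ be the closed ball of radius $b$ about $0$ in $\R^d$.

\begin{lm}\label{aver}
Let $F$ be a Borel Wiener functional with values in $\R^d$ or a cemetery point. Let $h\in\HH$ and $U\subset\R^d$. Suppose that, with probability at least $q>0$, the map $a\mapsto F(w+h+a\cdot l)$ is $K$-Lipschitz from $B_b$ to $\R^d$ and its image contains $U$. Then, for Borel $U'\subset U$,
\[
\PP(F\in U')\ge\frac{q\,|U'|}{2K^d|B_b|}\exp\Bigl(-\frac{\ell^2}2-\ell\sqrt{2(d+1)/q}\Bigr),\qquad\ell=\|h\|+b .
\]
\end{lm}

\begin{proof}
For $g=h+a\cdot l$, the Cameron--Martin formula reads
\[
\PP(F\in U')=\EE\bigl[\mathbf 1_{U'}(F(w+g))\,e^{-\la g,w\ra-\|g\|^2/2}\bigr].
\]
With probability at least $1-q/2$, the projection of $w$ on the span of $h,l_1,\dots,l_d$ has norm at most $\sqrt{2(d+1)/q}$. Restrict the expectation to the intersection of this event with the one in the hypothesis, and average over $a\in B_b$. There the preimage of $U'$ in $B_b$ has measure at least $K^{-d}|U'|$.
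\end{proof}

To check the hypothesis we use the following consequence of Brouwer's theorem. Let $A$ be a square matrix whose singular values are at least $\sigma$. If $G$ is continuous on $B_b$, then
\begin{equation}\label{brouwer}
\sup_{a\in B_b}|G(a)-z-Aa|\le\sigma b/2\quad\Longrightarrow\quad G(B_b)\supset z+B_{\sigma b/2}.
\end{equation}

\begin{lm}\label{local}
For every $n$ there are $\theta\in(0,1/2)$, $\delta\in(0,\theta^2/4)$, $\tau_*\in(0,\theta^2)$ and $c>0$ with the following property. Let $k\in\A_n$, $\tau\le\tau_*$ and $\rho=\sqrt\tau/\theta$, and let $\Xi$ be the chart at $(x,\rho)$. Then $\Phi_\tau(x,k)=\Xi_{\theta^2}(\zeta^*)$ with $|\zeta^*|\le1/4$, and
\[
p_{\rho^2(s'-s)}(\Xi_s\zeta,\Xi_{s'}\zeta')\ge\frac{c}{\Lambda(x,\rho)}
\]
for $(s,\zeta)$ and $(s',\zeta')$ in the boxes of radius $\delta$ about $(0,0)$ and $(\theta^2,\zeta^*)$, respectively.
\end{lm}

\begin{proof}
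Run the diffusion from $\Xi_s\zeta$ for time $\rho^2(s'-s)$, read it in the moving chart, and rescale time to $[0,1]$. Until it leaves $B$, it solves
\begin{equation}\label{chartsde}
dY_u=\sqrt{s'-s}\sum_iW_i\bigl(s+(s'-s)u,Y_u\bigr)\circ dw^i_u,\qquad Y_0=\zeta .
\end{equation}
Let $F=Y_1$ if $Y$ stays in $B_{3/4}$, and let $F$ be the cemetery point otherwise. Let $F_0(h)$ be the endpoint of (\ref{chartsde}) with $(s,s',\zeta)=(0,\theta^2,0)$, driven by $h\in\HH$. Fix $\theta$ so small that this trajectory stays in $B_{1/4}$ whenever $\|h\|\le n+1$. For such $h$ we have $\Phi_\tau(x,h)=\Xi_{\theta^2}(F_0(h))$. Put $\zeta^*=F_0(k)$.

All bounds below are uniform in $x,\tau,k$, because the $W_i$ are uniformly smooth. By (\ref{deriv}), $DF_0(k)$ is $d\Theta(0)^{-1}\mathcal R$ followed by the Jacobian of the flow in the chart, and the latter has a bounded inverse. For small $\tau_*$, Lemma \ref{gram} gives $\mathcal R\mathcal R^*\ge c\theta^{2L}Q_{x,\rho}$. The pullback of $Q_{x,\rho}$ is $\sum W_\beta\otimes W_\beta\ge c$. Hence $DF_0(k)DF_0(k)^*\ge\sigma^2$ for a uniform $\sigma>0$.

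Let $l_1,\dots,l_d$ be an orthonormal basis of $(\ker DF_0(k))^\perp$, and set $Aa=DF_0(k)(a\cdot l)$. The second derivative of $F_0$ is bounded. So there is a uniform $b\le1$ with
\[
|F_0(k+a\cdot l)-\zeta^*-Aa|\le\sigma b/4\qquad(a\in B_b).
\]

Now let $\delta<\sigma b/2$ be small. Suppose that $(s,s',\zeta)$ is as in the statement and that $\W$ is within distance $\delta$ of $k$. By {\bf (b)}, for all $a\in B_b$ the solution of (\ref{chartsde}) driven by $\W+a\cdot l$ stays in $B_{1/2}$. Its endpoint is within $\sigma b/4$ of $F_0(k+a\cdot l)$ and is uniformly Lipschitz in $a$. By (\ref{brouwer}), these endpoints cover $\zeta^*+B_\delta$.

By {\bf (a)} and {\bf (c)}, the condition on $\W$ has probability bounded below uniformly in $k\in\A_n$. Lemma \ref{aver} with $h=0$ gives $\PP(F\in U')\ge c|U'|$ for $U'\subset\zeta^*+B_\delta$. The claim follows, since $p$ is continuous and the Jacobian of $\Xi_{s'}$ is comparable to $\Lambda(x,\rho)$.
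\end{proof}

\begin{lm}\label{harnack}
Let $x\to x'$ be a step of duration $\tau\le\tau_*$. Then, for all $t\ge\tau$ and $y\in M$,
\[
p_t(x',y)\le C\,p_{t+\tau}(x,y),\qquad p_t(y,x)\le C\,p_{t+\tau}(y,x').
\]
\end{lm}

\begin{proof}
We keep the notation of Lemma \ref{local}. Put $u(s,\zeta)=p_{t+\tau-\rho^2s}(\Xi_s\zeta,y)$. For $|s-\theta^2|<\delta$ the time index is positive, and Lemma \ref{local} gives
\[
p_{t+\tau}(x,y)=\int p_{\rho^2s}(x,z)\,p_{t+\tau-\rho^2s}(z,y)\,dz\ge c\int_{|\zeta-\zeta^*|<\delta}u(s,\zeta)\,d\zeta .
\]
Integrating in $s$ and applying Lemma \ref{mean}, we get $p_{t+\tau}(x,y)\ge cu(\theta^2,\zeta^*)=cp_t(x',y)$.

For the second inequality put $u(s,\zeta)=p_{t+\rho^2s}(y,\Xi_s\zeta)$. For $|s|<\delta$,
\[
p_{t+\tau}(y,x')=\int p_{t+\rho^2s}(y,z)\,p_{\tau-\rho^2s}(z,x')\,dz\ge c\int_{|\zeta|<\delta}u(s,\zeta)\,d\zeta .
\]
Now apply Lemma \ref{mean} at $(0,0)$.
\end{proof}

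\section{Proof of the two-sided estimate}

We prove Theorem \ref{tm1}. Fix $n\ge n_0$. Let $t_0$ be the smaller of the time thresholds in Corollary \ref{tail} and Lemma \ref{local}, and write $N=N_t(x,y)$. Brownian scaling preserves the Cameron--Martin norm. So if $x=x_0,x_1,\dots,x_N=y$ is an optimal chain of steps, its control has norm at most $n\sqrt N$. By Lemma \ref{vol},
\begin{equation}\label{volchain}
e^{-C\sqrt N}\le\Lambda(x_j,\sqrt t)/\Lambda(x,\sqrt t)\le e^{C\sqrt N}\qquad(0\le j\le N).
\end{equation}

\medskip\noindent
{\it Upper bound.} For every $z$ we have $N\le N_{t/2}(x,z)+N_{t/2}(z,y)$. Therefore
\[
p_t(x,y)\le\int\bigl(\mathbf 1_{\{N_{t/2}(x,z)\ge N/2\}}+\mathbf 1_{\{N_{t/2}(z,y)\ge N/2\}}\bigr)p_{t/2}(x,z)\,p_{t/2}(z,y)\,dz .
\]
In the first term, bound $p_{t/2}(z,y)$ by (\ref{diag}) and use Corollary \ref{tail}. In the second, bound $p_{t/2}(x,z)$ by (\ref{diag}), and use (\ref{dual}), Schwarz' inequality and Corollary \ref{tail}. With (\ref{doubling}) this gives
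\[
p_t(x,y)\le Ce^{-2N}\bigl(\Lambda(x,\sqrt t)^{-1}+\Lambda(y,\sqrt t)^{-1}\bigr).
\]
If $N=\infty$, then $p_t(x,y)=0$. Otherwise (\ref{volchain}) yields the upper bound.

\medskip\noindent
{\it Lower bound.} We may assume $N<\infty$. Let $x_{j-1}\to x_j$ be a step of \emph{longest} duration $\tau$ in an optimal chain. By Lemma \ref{local}, (\ref{doubling}) and (\ref{volchain}),
\[
p_\tau(x_{j-1},x_j)\ge\frac{c}{\Lambda(x_{j-1},\sqrt t)}\ge\frac{c\,e^{-C\sqrt N}}{\Lambda(x,\sqrt t)} .
\]
Attach the other steps one at a time, first on the left and then on the right. Each is no longer than the part already assembled, so Lemma \ref{harnack} applies each time. We obtain $p_t(x,y)\ge C^{-(N-1)}p_\tau(x_{j-1},x_j)$. Since $N\ge1$, the lower bound follows. \qed

\section{Proof of the sharp upper bound and of Varadhan's formula}

\subsection{A weighted estimate}

We adapt the weighted $L^2$-method of Aronson \cite{ar} and Davies \cite{da}. A value function also serves as the weight in \cite{cpr}. In our setting $E_t$ may be discontinuous, and it may be infinite arbitrarily close to the pole. The two lemmas below deal with these two difficulties. We use the convention $0\cdot\infty=0$.

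\begin{lm}\label{weight}
Let $0<\lambda<1$ and $0<\tau<t\le1$. Let $0\le f_\tau\le p_\tau(x,\cdot)$ be Borel, and put $f_s=\int f_\tau(z)p_{s-\tau}(z,\cdot)\,dz$ for $s>\tau$. Then
\[
\int f_t^2\,e^{2\lambda E_t(x,\cdot)}\le C_\lambda\int f_\tau^2\,e^{2\lambda E_\tau(x,\cdot)},
\]
with $C_\lambda$ independent of $\kappa$. The same holds with the two arguments of $p$ and $E$ exchanged.
\end{lm}

\begin{proof}
For $A>0$ put $\Psi(s,z)=\exp(2\lambda(E_s(x,z)\wedge A))$. It is bounded, and it is upper semicontinuous by the implicit function theorem. A regular control followed by any control is regular. Hence
\begin{equation}\label{dpp}
\Psi(s+\sigma,\phi_\sigma(z,h))\le\Psi(s,z)\,e^{\lambda\|h\|^2}\qquad(h\in\HH_\sigma).
\end{equation}
Let $v=(v_1,\dots,v_r)$ and $\varphi\ge0$ be smooth on $(\tau,t)\times M$, with $\varphi$ compactly supported. Apply (\ref{dpp}) along the local flow of $\partial_s+V_0+\sum v_iV_i$ and integrate against $\varphi$. Change variables on the left hand side and differentiate at $\sigma=0$. This gives
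\[
-\iint\Psi\,\Bigl\{\partial_s\varphi+\dv\Bigl(\varphi V_0+\varphi\sum_iv_iV_i\Bigr)\Bigr\}\le\lambda\iint\Psi\,|v|^2\varphi .
\]

Take $v_i=-V_if/(f+b)$ and $\varphi=\chi_1(s)\chi_2(z)(f+b)^2$, with $b>0$ and nonnegative cutoffs $\chi_1,\chi_2$. Let $b\searrow0$, and then let $\chi_2\nearrow1$ with bounded gradient. The last limit is justified by the rapid decay of $f$ and its derivatives. For $m(s)=\int\Psi(s,\cdot)f_s^2$ we find, in the sense of distributions on $(\tau,t)$,
\[
m'\le\int\Psi\,\Bigl\{\partial_sf^2+\dv\Bigl(f^2V_0-\sum_if(V_if)V_i\Bigr)+\lambda\sum_i(V_if)^2\Bigr\}.
\]
The function $f$ solves an equation
\begin{equation}\label{fp}
\partial_sf=\tfrac12\sum_iV_i^2f-V_0f+\sum_ib_iV_if+b_0f
\end{equation}
with bounded $b_0,\dots,b_r$. So the expression in braces equals
\[
\sum_i\bigl\{(2b_i-a_i)fV_if-(1-\lambda)(V_if)^2\bigr\}+(2b_0+a_0)f^2 ,
\]
which is at most $C_\lambda f^2$. Thus $m'\le C_\lambda m$.

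It remains to reach the endpoints. By (\ref{dpp}) with $h=0$, the function $\Psi(s,e^{sV_0}z)$ is nonincreasing in $s$. Also $s\mapsto f_s$ is continuous from $[\tau,t]$ to $L^2$. Hence $\limsup_{s\searrow\tau}m(s)\le m(\tau)$ and $m(t)\le\liminf_{s\nearrow t}m(s)$. So $m(t)\le e^{C_\lambda}m(\tau)$, and we let $A\to\infty$.

Exchanging the arguments turns $E$ into the regular energy of the reversed system. It turns $f$ into a solution of (\ref{fp}) for that system, with all $b_j=0$. So the same proof applies.
\end{proof}

\begin{lm}\label{pole}
Let $0<\lambda<1$ and $t\le1$. Suppose that $p_s(x,\cdot)\le K(t/s)^{\nu_1}$ for all $s\le t$, where $\nu_1>0$. Then
\[
\int p_t(x,z)^2\,e^{2\lambda^2E_t(x,z)}\,dz\le C\kappa^{-\nu_1}K ,
\]
where $C$ depends on $\lambda$ and $\nu_1$ but not on $\kappa$. The same holds with the two arguments of $p$ and $E$ exchanged.
\end{lm}

\begin{proof}
Choose $\eta$ with $2^{\nu_1}\eta^{(1-\lambda)/2}\le1/4$. Take $R$ from Lemma \ref{key} and $n$ from Lemma \ref{replace}. Put $\tau_j=2^{-j}c\kappa t$, with $c\le1/2$ so small that Lemmas \ref{gram} and \ref{replace} apply.

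Let $j^*$ be the least $j\ge0$ for which the rescaled Brownian rough path on $[0,\tau_j]$ is $R$-good. By Lemma \ref{key}, $\PP(j^*\ge j)\le\eta^j$. Let $g_j$ be the density of $X_t$ on the event $\{j^*=j\}$. Then $p_t(x,\cdot)=\sum_jg_j$ almost everywhere, and
\begin{equation}\label{g1}
\int g_j^2\le K\eta^j .
\end{equation}

On $\{j^*=j\}$ we have $E_{\tau_j}(x,X_{\tau_j})\le n^2/2$, by Lemmas \ref{gram} and \ref{replace}. By the Markov property, $g_j$ is dominated by the function $f_t$ of Lemma \ref{weight} with
\[
f_{\tau_j}=p_{\tau_j}(x,\cdot)\,\mathbf 1_{\{E_{\tau_j}(x,\cdot)\le n^2/2\}} .
\]
Consequently
\begin{equation}\label{g2}
\int g_j^2\,e^{2\lambda E_t(x,\cdot)}\le C_\lambda e^{n^2}K(t/\tau_j)^{\nu_1}.
\end{equation}
H\"older's inequality, (\ref{g1}) and (\ref{g2}) give
\[
\int g_j^2\,e^{2\lambda^2E_t(x,\cdot)}\le C\kappa^{-\nu_1}K\,4^{-j}.
\]
Now sum over $j$ by Minkowski's inequality.

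For the exchanged statement use $\hat X$ with the multiplicative weight $D_t$ of (\ref{dual}). By Schwarz' inequality, (\ref{g1}) then holds with $C\eta^{j/2}$ in place of $\eta^j$. Our choice of $\eta$ allows for this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm2}]
Take $\lambda^2=1-\delta/2$. Since $E_t(x,y)\le E_{t/2}(x,z)+E_{t/2}(z,y)$, we have
\[
p_t(x,y)\,e^{\lambda^2E_t(x,y)}\le\bigl\|p_{t/2}(x,\cdot)e^{\lambda^2E_{t/2}(x,\cdot)}\bigr\|_{L^2}\bigl\|p_{t/2}(\cdot,y)e^{\lambda^2E_{t/2}(\cdot,y)}\bigr\|_{L^2}.
\]
By (\ref{diag}) and (\ref{doubling}), Lemma \ref{pole} applies with $\nu_1=dL/2$. It bounds the right hand side by $C(\Lambda(x,\sqrt t)\Lambda(y,\sqrt t))^{-1/2}$. If $E_t(x,y)=\infty$, this forces $p_t(x,y)=0$. Otherwise Lemma \ref{vol} gives
\[
\Lambda(x,\sqrt t)/\Lambda(y,\sqrt t)\le e^{C(1+\sqrt{E_t(x,y)})}\le C_\delta e^{\delta E_t(x,y)},
\]
and (\ref{up1}) follows.

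For (\ref{up2}), apply the same argument to $(V_0,\ve V_1,\dots,\ve V_r)$. This system satisfies {\bf (A1)} uniformly in $\ve$, and {\bf (A2)} with the constant $\kappa\ve^{2L}$. Its regular energy is $E_t/\ve^2$. By (\ref{ks}), Lemma \ref{pole} applies with $\nu_1=\nu_0$ and $K=C(\kappa\ve^{2L}t)^{-\nu_0}$.
\end{proof}

\subsection{Proof of Theorem \ref{tm3}}

Let $\mu^\ve$ be the unnormalized pinned measure on $\mathcal P$. Its total mass is $p_1^\ve(x,y)$. Consider cylinder sets
\[
\mathcal U=\{\gamma\mid\gamma_{t_1}\in U_1,\dots,\gamma_{t_m}\in U_m\},
\]
with $m\ge0$, $0=t_0<t_1<\dots<t_m<1$ and bounded open $U_j\subset M$. Then
\[
\mu^\ve(\mathcal U)=\int_{U_1\times\dots\times U_m}p^\ve_{t_1}(x,z_1)\cdots p^\ve_{1-t_m}(z_m,y)\,dz .
\]
Let $i(\mathcal U)$ be the infimum of $\|h\|^2/2$ over regular $h$ with $\phi_1(x,h)=y$ and $\phi_\cdot(x,h)\in\mathcal U$. We claim that
\begin{equation}\label{cyl}
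\lim_{\ve\searrow0}\ve^2\log\mu^\ve(\mathcal U)=-i(\mathcal U).
\end{equation}
For $m=0$ this is the first assertion of the theorem.

The upper bound in (\ref{cyl}) follows by applying (\ref{up2}) to each factor, since a concatenation of regular controls is regular.

The lower bound is essentially that of \cite{bl}. Fix $h$ as in the definition of $i(\mathcal U)$, and an orthonormal basis $l_1,\dots,l_d$ of $(\ker D\phi_1(x,h))^\perp$. Let $F$ be $X_1^\ve$, read in a fixed chart about $y$. It is sent to the cemetery if $X^\ve\notin\mathcal U$ or if $X_1^\ve$ is outside the chart. Choose $R$ with $\PP(\|\W\|_\alpha\le R)\ge1/2$.

On this event, {\bf (b)} shows that $X^\ve(w+(h+a\cdot l)/\ve)$ tends to $\phi(x,h+a\cdot l)$, uniformly in time, in $w$ and in $|a|\le1$. It is also uniformly Lipschitz in $a$. Fix a small $b>0$. By (\ref{brouwer}), for small $\ve$ Lemma \ref{aver} applies with the shift $h/\ve$, the radius $b/\ve$, $K=C\ve$, $q=1/2$ and a fixed neighborhood $U$ of $y$.

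The density of $X^\ve_1$ on $\{X^\ve\in\mathcal U\}$ is $z\mapsto\EE[\mathbf 1_{\mathcal U}(X^\ve)p^\ve_{1-t_m}(X^\ve_{t_m},z)]$. It is continuous, and equals $\mu^\ve(\mathcal U)$ at $z=y$. Hence
\[
\mu^\ve(\mathcal U)\ge c\exp\Bigl(-\frac{(\|h\|+b)^2}{2\ve^2}-\frac C\ve\Bigr).
\]
Letting $\ve\searrow0$ and then $b\searrow0$ proves (\ref{cyl}).

The sets $\mathcal U$ form a base for pointwise convergence on $\mathcal P$. By Theorem 4.1.11 of \cite{dz}, (\ref{cyl}) gives a weak large deviation principle in that topology with rate function $\sup_{\mathcal U\ni\gamma}i(\mathcal U)$. This supremum is at most $\mathcal I(\gamma)$, since each $\mathcal U$ is open in the uniform topology. It is at least $\mathcal I(\gamma)$, since trajectories of bounded energy are equicontinuous, so that convergence at a dense set of times implies uniform convergence.

Finally, by (\ref{up2}), the restriction of $\mu^\ve$ to times in $[0,1/2]$ is at most $C\ve^{-\nu}$ times the law of $X^\ve$. Its time reversal on $[0,1/2]$ is at most $C\ve^{-\nu}$ times the weighted law of the reversed diffusion in (\ref{dual}), and the weight is bounded in $L^2$. Both unconditioned diffusions are exponentially tight by the Freidlin--Wentzell theory. Hence $\mu^\ve$ is exponentially tight in the uniform topology. By Lemma 1.2.18 and Corollary 4.2.6 of \cite{dz}, the full principle holds in that topology and $\mathcal I$ is good. Dividing by the total mass completes the proof. \qed

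\begin{thebibliography}{99}

\bibitem{aks} S. Aida, S. Kusuoka and D. Stroock, On the support of Wiener functionals, Pitman Res. Notes Math. Ser. 284 (1993), 3--34.

\bibitem{ar} D. G. Aronson, Bounds for the fundamental solution of a parabolic equation, Bull. Amer. Math. Soc. 73 (1967), 890--896.

\bibitem{bbn} D. Barilari, U. Boscain and R. W. Neel, Small-time heat kernel asymptotics at the sub-Riemannian cut locus, J. Differential Geom. 92 (2012), 373--416.

\bibitem{ba} G. Ben Arous, D\'eveloppement asymptotique du noyau de la chaleur hypoelliptique hors du cut-locus, Ann. Sci. \'Ecole Norm. Sup. 21 (1988), 307--331.

\bibitem{bl} G. Ben Arous and R. L\'eandre, D\'ecroissance exponentielle du noyau de la chaleur sur la diagonale I, II, Probab. Theory Related Fields 90 (1991), 175--202, 377--402.

\bibitem{bi} J.-M. Bismut, Large deviations and the Malliavin calculus, Birkh\"auser, 1984.

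\bibitem{cll} T. Cass, C. Litterer and T. Lyons, Integrability and tail estimates for Gaussian rough differential equations, Ann. Probab. 41 (2013), 3026--3050.

\bibitem{cpr} G. Cibelli, S. Polidoro and F. Rossi, Sharp estimates for Geman--Yor processes and applications to arithmetic average Asian options, J. Math. Pures Appl. 129 (2019), 87--130.

\bibitem{cmp} C. Cinti, S. Menozzi and S. Polidoro, Two-sided bounds for degenerate processes with densities supported in subsets of $\R^N$, Potential Anal. 42 (2015), 39--98.

\bibitem{cht} Y. Colin de Verdi\`ere, L. Hillairet and E. Tr\'elat, Small-time asymptotics of hypoelliptic heat kernels near the diagonal, nilpotentization and related results, Ann. H. Lebesgue 4 (2021), 897--971.

\bibitem{da} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, Amer. J. Math. 109 (1987), 319--333.

\bibitem{dm} F. Delarue and S. Menozzi, Density estimates for a random noise propagating through a chain of differential equations, J. Funct. Anal. 259 (2010), 1577--1630.

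\bibitem{dz} A. Dembo and O. Zeitouni, Large deviations techniques and applications, 2nd ed., Springer, 1998.

\bibitem{fr} J. Franchi, Small time asymptotics for an example of strictly hypoelliptic heat kernel, arXiv:1209.1946.

\bibitem{fv} P. Friz and N. Victoir, Multidimensional stochastic processes as rough paths, Cambridge Univ. Press, 2010.

\bibitem{ho} L. H\"ormander, Hypoelliptic second order differential equations, Acta Math. 119 (1967), 147--171.

\bibitem{in} Y. Inahama, Large deviations for rough path lifts of Watanabe's pullbacks of delta functions, Int. Math. Res. Not. (2016), 6378--6414.

\bibitem{it} Y. Inahama and S. Taniguchi, Short time full asymptotic expansion of hypoelliptic heat kernel at the cut locus, Forum Math. Sigma 5 (2017), e16; arXiv:1603.01386.

\bibitem{js} D. Jerison and A. S\'anchez-Calle, Estimates for the heat kernel for a sum of squares of vector fields, Indiana Univ. Math. J. 35 (1986), 835--854.

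\bibitem{ko} J. J. Kohn, Pseudo-differential operators and hypoellipticity, Proc. Sympos. Pure Math. 23 (1973), 61--69.

\bibitem{ks2} S. Kusuoka and D. Stroock, Applications of the Malliavin calculus II, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 32 (1985), 1--76.

\bibitem{ks3} S. Kusuoka and D. Stroock, Applications of the Malliavin calculus III, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 34 (1987), 391--442.

\bibitem{le} R. L\'eandre, Majoration en temps petit de la densit\'e d'une diffusion d\'eg\'en\'er\'ee, Probab. Theory Related Fields 74 (1987), 289--294; Minoration en temps petit de la densit\'e d'une diffusion d\'eg\'en\'er\'ee, J. Funct. Anal. 74 (1987), 399--414.

\bibitem{nsw} A. Nagel, E. M. Stein and S. Wainger, Balls and metrics defined by vector fields I, Acta Math. 155 (1985), 103--147.

\bibitem{ns} R. W. Neel and L. Sacchelli, Uniform, localized asymptotics for sub-Riemannian heat kernels, their logarithmic derivatives, and associated diffusion bridges, arXiv:2012.12888.

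\bibitem{pe} P. Perruchaud, Small time expansion for a strictly hypoelliptic kernel, arXiv:2301.06904.

\bibitem{po} S. Polidoro, A global lower bound for the fundamental solution of Kolmogorov--Fokker--Planck equations, Arch. Rational Mech. Anal. 137 (1997), 321--340.

\bibitem{ss} B. Stovall and B. Street, Coordinates adapted to vector fields: canonical coordinates, Geom. Funct. Anal. 28 (2018), 1780--1862.

\bibitem{st} B. Street, Multi-parameter Carnot--Carath\'eodory balls and the theorem of Frobenius, Rev. Mat. Iberoam. 27 (2011), 645--732.

\end{thebibliography}
\end{document}
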